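\documentclass[12pt,fleqn]{amsart}

\usepackage{enumerate}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\li}{\ell_\infty}
\newcommand{\E}{\mathbb E}
\newcommand{\cG}{\mathcal G}

\begin{document}

\baselineskip=17pt

\title[The finite-dimensional $P_\lambda$ problem]
{The finite-dimensional $P_\lambda$ problem:\\ A counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $\lambda>4$ and all large $n$ we construct an $n$-dimensional $\lambda$-complemented subspace of some $\ell_\infty^N$ whose Banach--Mazur distance to $\ell_\infty^n$ is at least $(\log n)^{c}$, where $c=c(\lambda)>0$.
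\end{abstract}

\maketitle

\section{Introduction}

A Banach space is a \emph{$P_\lambda$-space} if it is the range of a projection of norm at most $\lambda$ in every Banach space containing it. By the Hahn--Banach theorem, this is true of every space $X$ with $d(X,\li^n)\le\lambda$, where $d$ is the Banach--Mazur distance. The converse is an old question, known as the finite-dimensional $P_\lambda$ problem; see Lassak and Szarek \cite[Problem 23]{LS26} for a recent account.

\begin{problem}\label{plambda}
Is there a function $f$ such that $d(X,\li^n)\le f(\lambda)$ for every $n$ and every $n$-dimensional $P_\lambda$-space $X$?
\end{problem}

Every $\lambda$-complemented subspace of $\li^N$ is a $P_\lambda$-space, and every finite-dimensional space embeds almost isometrically into some $\li^N$. So Problem \ref{plambda} is the complemented subspace problem for spaces $C(K)$ with $K$ finite, the constants being independent of $K$. By duality, it is equivalent to the same problem for $\ell_1^N$.

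For infinite $K$, Plebanek and Salguero Alarc\'on \cite{PS23} found a complemented subspace of $C(K)$ that is isomorphic to no space of continuous functions. By \cite{HMST}, it is not even isomorphic to a Banach lattice. Their space is $1$-complemented and its pathology comes from a transfinite diagonalization, so it leaves Problem \ref{plambda} untouched. In finite dimensions the known results point towards a positive answer:

\begin{enumerate}
\item An $n$-dimensional $P_1$-space is isometric to $\li^n$; see Nachbin \cite{Na50}.
\item For real spaces, $f(\lambda)$ exists when $\lambda$ is close to $1$, by a theorem of Zippin \cite{Zi81}. Der\c{e}gowska and Lewandowska \cite{DL26} recently extended the range to $\lambda<22/21$.
\item The answer is positive for spaces with a $1$-unconditional basis; see Lindenstrauss and Pe\l czy\'nski \cite{LP68}.
\item Every $n$-dimensional $P_\lambda$-space contains a good copy of $\li^k$ with $k$ proportional to $n$; this is due to Bourgain \cite{Bo82}.
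\item A well complemented subspace of $\ell_p^N$ of sufficiently small codimension is well isomorphic to some $\ell_p^k$; see Johnson and Schechtman \cite{JS91}.
\end{enumerate}

In view of (4), it is natural to consider also the following weaker form of Problem \ref{plambda}. We say that $X$ \emph{$D$-embeds} into $Y$ if $d(X,Y_0)\le D$ for some subspace $Y_0$ of $Y$.

\begin{problem}\label{embed}
Is there a function $f$ such that every $n$-dimensional $P_\lambda$-space $f(\lambda)$-embeds into $\li^M$ for some $M\le f(\lambda)\,n$?
\end{problem}

We answer both questions in the negative, for real and for complex scalars.

\begin{theorem}\label{main}
For every $\lambda>4$ there is a constant $C$ with the following property. Whenever $D\ge2$ and $n\ge\exp(D^C)$, there is a projection $P$ on some $\li^N$, with range $X$ of dimension $n$, such that
\begin{enumerate}[(i)]
\item $\|P\|\le\lambda$;
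\item $d(\ker P,\li^{N-n})\le12$;
\item $X$ does not $D$-embed into $\li^M$ for any $M\le n^{1+D^{-C}}$.
\end{enumerate}
In particular, for all large $n$ there is an $n$-dimensional $P_\lambda$-space $X$ with
\[ d(X,\li^n)\ge(\log n)^{1/C}. \]
\end{theorem}

By (ii), a quotient of $\li^N$ by a good copy of $\li^{N-n}$ can be far from $\li^n$. This has the same form as the decomposition in \cite{PS23}, where the complement of the counterexample is a space of continuous functions.

The exponent in (iii) exceeds $1$ for every $D$, but tends to $1$ as $D$ grows. Our second result shows that this is unavoidable.

\begin{theorem}\label{upper}
There is an absolute constant $C_0$ such that, given $\lambda\ge1$ and $0<\eps\le1$, every $P_\lambda$-space of sufficiently large dimension $n$ can be $(2\lambda)^{C_0/\eps}$-embedded into $\li^M$ for some $M\le n^{1+\eps}$.
\end{theorem}

We do not know the answer to Problem \ref{plambda} for $22/21\le\lambda\le4$, nor whether the distance can grow like a power of $n$ for a fixed $\lambda$.

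The idea behind Theorem \ref{main} is as follows. We take a matrix $H$ of norm one which factors, with a constant $\kappa$ close to $1$, through a much smaller $\li$-space. Applying this to $m$ tensor factors, we compress a tensor power of $H$ $m$ times at the cost $\kappa^m$. In Section \ref{sec:rect} we show that a cost exponential in $m$ is necessary if the factorization is to pass through an $\li$-space. On the other hand, in Sections \ref{sec:frame} and \ref{sec:chains} we arrange the $m$ compressions along the diagonal of an almost tridiagonal projection. Only neighbouring compressions interact, so the norm of the projection is about $(1+\sqrt\kappa)^2$ whatever $m$ is. The tensor power then factors approximately through the small range of the projection, at a bounded cost. The two facts are put together in Section \ref{sec:final}. The last section deals with $\ell_1^N$ and Banach lattices, and contains the proof of Theorem \ref{upper}.

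Two of our tools are adapted from other areas. The projection imitates the Powers--Rieffel projections \cite{Ri81} and the Littlewood--Paley retractions of Besov spaces. The lower bound is a weighted form of the corruption method of communication complexity and of its direct product property; compare \cite{BPSW}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Matrices and factorization}
By an \emph{$\li$-space} we mean a space $\li(\Omega)$ with $\Omega$ finite. Direct sums carry the maximum norm, so a direct sum of $\li$-spaces is an $\li$-space. Operators between such spaces are identified with matrices, and
\[ \|T\|=\max_x\sum_y|T(x,y)|. \]
The Kronecker product satisfies $\|T\otimes T'\|=\|T\|\,\|T'\|$. We write $I_j$ for the identity of $\li^j$, so that $T\otimes I_j$ is the direct sum of $j$ copies of $T$. A \emph{contraction} is an operator of norm at most $1$.

An operator $S$ \emph{$\kappa$-factors through} an operator $T$ if $S=ATB$ with $\|A\|\,\|B\|\le\kappa$. We can always rescale so that $\|A\|,\|B\|\le\sqrt\kappa$. Factoring through a space means factoring through its identity.

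\begin{lemma}\label{extend}
If an operator between $\li$-spaces $\kappa$-factors through $X$, and $X$ $D$-embeds into $\li^M$, then the operator $\kappa D$-factors through $\li^M$.
\end{lemma}

\begin{proof}
An operator from a subspace of $\li^M$ into an $\li$-space extends to $\li^M$ with the same norm, by the Hahn--Banach theorem applied to each coordinate.
\end{proof}

\subsection{Two polynomials}
For a polynomial $f$ in the variable $z$, let $\|f\|_1$ be the sum of the moduli of its coefficients. This norm is submultiplicative, and $\|f(T)\|\le\|f\|_1$ for every contraction $T$. The following polynomials will play the roles of cosine and sine.

\begin{lemma}\label{poly}
For every $\eps>0$ there are real polynomials $c,s$ such that $c(1)=0$ and
\[ \|c\|_1\le2,\qquad \|s\|_1\le1,\qquad \|cs\|_1\le1+\eps,\qquad \|c^2+zs^2-1\|_1\le\eps. \]
\end{lemma}

\begin{proof}
Fix an integer $r\ge19/\eps$. The polynomial $\phi=(1+z+\dots+z^{t-1})/t$ satisfies $\|z^i\phi-\phi\|_1\le2i/t$. So we can put $\phi_0=1$ and choose successively polynomials $\phi_1,\dots,\phi_r$ of this form with
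\[ \|z\phi_j-\phi_j\|_1\le1/r,\qquad \|\phi_i\phi_j-\phi_j\|_1\le1/r\qquad(0\le i<j\le r). \]
Let $x_j=j\pi/(2r)$. Given a real function $f$ on $[0,\pi/2]$, put $f_0=f(0)$, $f_j=f(x_j)-f(x_{j-1})$ for $1\le j\le r$, and
\[ \widetilde f=\sum_{j=0}^rf_j\phi_j. \]
The map $f\mapsto\widetilde f$ is linear and preserves constants. Moreover, $\widetilde f(1)=f(\pi/2)$, and $\|\widetilde f\|_1$ is at most $|f(0)|$ plus the total variation of $f$.

Since $(fg)_k=\sum_{\max(i,j)=k}f_ig_j$, we have
\[ \widetilde f\,\widetilde g-\widetilde{fg}=\sum_{i,j}f_ig_j\big(\phi_i\phi_j-\phi_{\max(i,j)}\big). \]
Let $f,g\in\{\cos,\sin\}$. The terms with $i\ne j$ contribute at most $4/r$ to the norm. The term with $i=j=0$ vanishes, and each of the remaining $r$ terms contributes at most $2(\pi/2r)^2$. Hence $\|\widetilde f\,\widetilde g-\widetilde{fg}\|_1\le9/r$.

Take $c=\widetilde{\cos}$ and $s=\widetilde{\sin}$. Then $c(1)=0$, $\|c\|_1\le2$, $\|s\|_1\le1$ and $\|c^2+s^2-1\|_1\le18/r$. As $\sin0=0$, we also have $\|zs^2-s^2\|_1\le\|zs-s\|_1\le1/r$. Finally, the function $\sin\cdot\cos$ vanishes at $0$ and has total variation $1$, so $\|cs\|_1\le1+9/r$.
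\end{proof}

\section{The framework}\label{sec:frame}

Our projections are built from the following data.

\begin{definition}\label{chain}
Let $1\le\kappa\le2$, $\delta>0$ and $m\ge1$. A \emph{$(\kappa,\delta)$-chain of length $m$} consists of $\li$-spaces $E_0,\dots,E_{m+1}$ and operators $U_k\colon E_{k-1}\to E_k$ and $V_k\colon E_k\to E_{k-1}$, for $1\le k\le m+1$, such that
\begin{enumerate}[CH(1)]
\item $\|U_k\|\le\sqrt\kappa$ and $\|V_k\|\le\sqrt\kappa$;
\item $T_k:=U_kV_k$ is a contraction on $E_k$;
\item $\|T_kV_{k+1}-V_{k+1}\|\le\delta$ and $\|U_{k+1}T_k-U_{k+1}\|\le\delta$ for $1\le k\le m$.
\end{enumerate}
\end{definition}

The point of the next result is that nothing in it depends on $m$ or on the dimensions of $E_1,\dots,E_{m+1}$.

\begin{proposition}\label{projection}
Given $1\le\kappa\le2$ and $\lambda>(1+\sqrt\kappa)^2$, there is $\delta>0$ such that for every $(\kappa,\delta)$-chain, of any length $m$, there is a projection $P$ on $E=E_0\oplus\dots\oplus E_m$ with the following properties:
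\begin{enumerate}[(i)]
\item $\|P\|\le\lambda$, and the range $X$ of $P$ has the same dimension as $E_0$;
\item $d(\ker P,\,E_1\oplus\dots\oplus E_m)\le12$;
\item some operator $Y$ with $\|Y-T_{m+1}\|\le1/2$ $\,2\lambda$-factors through $X$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $0<\eps\le1/200$ with $(1+\eps)(1+\sqrt\kappa)^2+40\eps\le\lambda$, and let $c,s$ be given by Lemma \ref{poly}. Write $c=(z-1)c_1$ and choose $\delta>0$ with $\delta\|c_1\|_1\le\eps$.

Consider a $(\kappa,\delta)$-chain and put $C_k=c(T_k)$ and $S_k=s(T_k)$ for $1\le k\le m$. By CH(2) and CH(3),
\begin{equation}\label{eq:small}
\|C_kV_{k+1}\|\le\eps,\qquad\|U_{k+1}C_k\|\le\eps\qquad(1\le k\le m).
\end{equation}
Below, every term containing $C_0$ or $S_{m+1}$ is understood to be zero. Let $E'=E_1\oplus\dots\oplus E_m$, and define $\Delta\colon E\to E'$ and $R\colon E'\to E$ by
\begin{align*}
(\Delta f)_k&=C_kf_k-S_kU_kf_{k-1} &&(1\le k\le m),\\
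(Rg)_k&=C_kg_k-V_{k+1}S_{k+1}g_{k+1} &&(0\le k\le m).
\end{align*}
Both operators have norm at most $2+\sqrt2$. Since $U_kV_k=T_k$ commutes with $S_k$,
\[ (\Delta Rg)_k=(C_k^2+T_kS_k^2)g_k-C_kV_{k+1}S_{k+1}g_{k+1}-S_kU_kC_{k-1}g_{k-1}. \]
Lemma \ref{poly} and \eqref{eq:small} give $\|\Delta R-I\|\le3\eps$. So $\Delta R$ is invertible, and
\[ P=I-R(\Delta R)^{-1}\Delta \]
is a projection with range $X=\ker\Delta$ and kernel $R(E')$. As $\Delta$ is onto, $\dim X=\dim E_0$. The operator $(\Delta R)^{-1}\Delta$ is a left inverse of $R$, and $(2+\sqrt2)^2/(1-3\eps)\le12$. This proves (ii).

To estimate $\|P\|$, we compare $P$ with $Q=I-R\Delta$. We have
\begin{equation}\label{eq:PQ}
\|P-Q\|\le(2+\sqrt2)^2\,\frac{3\eps}{1-3\eps}\le40\eps,
\end{equation}
and
\begin{align*}
(Qf)_k={}&C_kS_kU_kf_{k-1}+(I-C_k^2)f_k\\
&-V_{k+1}S_{k+1}^2U_{k+1}f_k+V_{k+1}S_{k+1}C_{k+1}f_{k+1}.
\end{align*}
Here $\|C_kS_k\|\le1+\eps$ and $\|I-C_k^2\|\le\|zs^2\|_1+\eps\le1+\eps$. Therefore
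\[ \|Q\|\le(1+\eps)(\sqrt\kappa+1+\kappa+\sqrt\kappa)=(1+\eps)(1+\sqrt\kappa)^2, \]
and (i) follows.

Let $P_{mm}$ and $Q_{mm}$ be the blocks of $P$ and $Q$ acting from $E_m$ to $E_m$, and put $Y=U_{m+1}P_{mm}V_{m+1}$. By CH(1) and (i), $Y$ $2\lambda$-factors through $X$. Since $Q_{mm}=I-C_m^2$, we have
\[ U_{m+1}Q_{mm}V_{m+1}=T_{m+1}-(U_{m+1}C_m)(C_mV_{m+1}). \]
By \eqref{eq:small} and \eqref{eq:PQ}, $\|Y-T_{m+1}\|\le\eps^2+80\eps\le1/2$.
\end{proof}

\section{Chains from tensor powers}\label{sec:chains}

We now produce chains in which $E_0$ is much smaller than $E_{m+1}$. Condition CH(3) comes from the following observation on long products.

\begin{lemma}\label{shift}
Let $L=2h$ with $h\ge1$ an integer, and let $Z=Z_L\cdots Z_1$ be a product of contractions on an $\li$-space $F$. There are contractions $T\colon F^{L+1}\to F^{L+1}$, $\iota\colon F\to F^{L+1}$ and $\rho\colon F^{L+1}\to F$ such that
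\begin{enumerate}[(i)]
\item $T$ $1$-factors through $Z_1\oplus\dots\oplus Z_L$;
\item $\rho\iota=Z$;
\item $\|T\iota-\iota\|\le2/h$ and $\|\rho T-\rho\|\le2/h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the coordinates of $F^{L+1}$ from $0$ to $L$. Put $(Tf)_0=0$ and $(Tf)_i=Z_if_{i-1}$ for $i\ge1$, which gives (i). With empty products equal to the identity, define
\[ (\iota x)_i=\min(1,i/h)\,Z_i\cdots Z_1x,\qquad \rho f=\frac1h\sum_{i=h+1}^{L}Z_L\cdots Z_{i+1}f_i. \]
Then (ii) is clear. Applying $T$ to $\iota x$ replaces the weight $\min(1,i/h)$ by $\min(1,(i-1)/h)$ for $i\ge1$. Applying $\rho$ to $Tf$ changes the range of summation to $h\le i\le L-1$. This gives (iii).
\end{proof}

\begin{proposition}\label{tensor}
Let $1\le\kappa\le2$, $\delta>0$, and let $L\ge6/\delta$ be an even integer. Suppose that a contraction $H$ on $\li^{v^2}$ $\kappa$-factors through $\li^{2v}$. Given integers $m,j\ge1$, put $\tau=L+L^2+\dots+L^m$. Then there is a $(\kappa,\delta)$-chain of length $m$ with
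\[ T_{m+1}=H^{\otimes\tau}\otimes I_j\qquad\text{and}\qquad\dim E_0=(2L/v)^m\,v^{2\tau}j. \]
\end{proposition}

\begin{proof}
Put $\tau_0=0$ and $\tau_k=L(\tau_{k-1}+1)$, so that $\tau_m=\tau$. Starting from $j_m=j$, define
\[ j_k'=v^{2(\tau_k-\tau_{k-1}-1)}j_k,\qquad j_{k-1}=2vL\,j_k'\qquad(k=m,\dots,1). \]
Let $Z_k=H^{\otimes\tau_k}\otimes I_{j_k}$, acting on an $\li$-space $F_k$ of dimension $v^{2\tau_k}j_k$. Then $\dim F_{k-1}=(2L/v)\dim F_k$, and $Z_0$ is the identity of $F_0$.

Fix $1\le k\le m$ and divide the $\tau_k$ tensor factors into $L$ groups of size $\tau_{k-1}+1$. Then $Z_k=Z_{k,L}\cdots Z_{k,1}$, where $Z_{k,i}$ acts by $H$ on each factor of the $i$-th group and by the identity elsewhere. After relabelling the coordinates,
\[ Z_{k,i}=H^{\otimes\tau_{k-1}}\otimes H\otimes I_{j_k'}. \]
We factor the \emph{single} middle copy of $H$ through $\li^{2v}$. This shows that $Z_{k,i}$ $\kappa$-factors through $H^{\otimes\tau_{k-1}}\otimes I_{2vj_k'}$. Consequently, $Z_{k,1}\oplus\dots\oplus Z_{k,L}$ $\kappa$-factors through $Z_{k-1}$.

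Apply Lemma \ref{shift} to this product. We get the space $E_k=F_k^{L+1}$ and contractions $T_k,\iota_k,\rho_k$ with $\rho_k\iota_k=Z_k$ and
\[ T_k=A_kZ_{k-1}B_k,\qquad\|A_k\|,\|B_k\|\le\sqrt\kappa. \]
At the lower end put $E_0=F_0$ and $\iota_0=\rho_0=I$. At the upper end put $E_{m+1}=F_m$, $T_{m+1}=Z_m$ and $A_{m+1}=B_{m+1}=I$. Finally, define
\[ U_k=A_k\rho_{k-1},\qquad V_k=\iota_{k-1}B_k\qquad(1\le k\le m+1). \]
Then $U_kV_k=A_kZ_{k-1}B_k=T_k$, so CH(1) and CH(2) hold. By Lemma \ref{shift}(iii), both norms in CH(3) are at most $4\sqrt2/L\le\delta$.
\end{proof}

\section{Rectangles versus factorization}\label{sec:rect}

In this section we choose the matrix $H$. A factorization through $\li^M$ writes a matrix as a sum of $M$ matrices of rank one. We shall force $M$ to be large by making sure that no large rectangle lies almost entirely in the support of $H$.

Fix a prime $p$ and let $v=(p^r-1)/(p-1)$, where $r\ge2$. We call such numbers $v$ \emph{admissible}. Let $\Pi$ be the set of one-dimensional subspaces of $\mathbb F_p^r$, so that $|\Pi|=v$. For $x,y\in\Pi$ put $\Phi(x,y)=1$ if $x$ and $y$ are orthogonal for the standard bilinear form, and $\Phi(x,y)=0$ otherwise. Each row of the symmetric matrix $\Phi$ contains $b=(p^{r-1}-1)/(p-1)$ ones, and $v=pb+1$. Hence $\sigma=b/v$ satisfies
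\[ 1/(p+1)\le\sigma\le1/p. \]
Writing $J$ for the $v\times v$ matrix of ones, we define
\[ H=\frac1K\,(\Phi\otimes J-J\otimes\Phi),\qquad K=2b(v-b)=2\sigma(1-\sigma)v^2. \]
Note that $K\ge v^2/(2p)$. Let $G=K|H|$, the modulus being taken entrywise. The entry of $G$ at $((x,x'),(y,y'))$ is $1$ if $\Phi(x,y)\ne\Phi(x',y')$, and $0$ otherwise. So every row of $G$ contains exactly $K$ ones.

\begin{lemma}\label{gadget}
The matrices $H$ and $G$ have the following properties.
\begin{enumerate}[(i)]
\item $H$ is a contraction on $\li(\Pi^2)$ and it $\frac p{p-1}$-factors through $\li^{2v}$.
\item There is a real matrix $W$ which equals $1$ on the support of $G$, has all entries at least $-p$, and has norm at most $2v$ on $\ell_2(\Pi^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clearly $\|H\|=1$. For $f\in\li(\Pi^2)$ put
\[ g(x)=\frac1{bv}\sum_{y,y'}\Phi(x,y)f(y,y'),\qquad g'(x')=\frac1{bv}\sum_{y,y'}\Phi(x',y')f(y,y'). \]
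The map $f\mapsto(g,g')$ is a contraction into $\li^{2v}$, and
\[ Hf(x,x')=\frac{bv}K\big(g(x)-g'(x')\big). \]
Since $2bv/K=1/(1-\sigma)\le p/(p-1)$, this proves (i).

Any two distinct rows of $\Phi$ have the same number $b'$ of common ones, so $\Phi^2=(b-b')I+b'J$. The matrix $\Psi=\Phi-\sigma J$ vanishes on constants and agrees with $\Phi$ on their orthogonal complement. Thus its norm on $\ell_2(\Pi)$ is at most $\sqrt b$. Put
\[ W=-\frac{\Psi\otimes\Psi}{\sigma(1-\sigma)}. \]
Its norm on $\ell_2(\Pi^2)$ is at most $v/(1-\sigma)\le2v$. It equals $1$ on the support of $G$. Its other entries are $-(1-\sigma)/\sigma\ge-p$ and $-\sigma/(1-\sigma)\ge-1$.
\end{proof}

We measure rectangles by a quantity that behaves well under tensor products. Put
\[ q=\lceil\log_2v^2\rceil,\qquad\theta=\frac1{2pq}\le\frac14. \]
For a nonnegative square matrix $A$, let $\beta(A)$ be the least constant such that
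\[ \sum_{x,y}A(x,y)\big(\mu(x)\nu(y)\big)^{1-\theta}\le\beta(A)\big(\|\mu\|_1\|\nu\|_1\big)^{1-\theta} \]
for all nonnegative vectors $\mu,\nu$.

\begin{lemma}\label{mult}
We have $\beta(A\otimes A')\le\beta(A)\beta(A')$ and $\beta(I_j)\le1$.
\end{lemma}

\begin{proof}
In the sum defining $\beta(A\otimes A')$, first sum over the second coordinates. This bounds it by $\beta(A')$ times the corresponding sum for $A$, with $\mu$ and $\nu$ replaced by their first marginals. For the second assertion, probability vectors $\mu,\nu$ satisfy $\sum_x(\mu(x)\nu(x))^{1-\theta}\le\sum_x(\mu(x)\nu(x))^{1/2}\le1$.
\end{proof}

It is essential in the next lemma that the constant is raised to the power $\theta$ and does not depend on $v$.

\begin{lemma}\label{corruption}
With $\Lambda=2^{101}p$, we have $\beta(G)\le(\Lambda K)^\theta$.
\end{lemma}

\begin{proof}
Let $\mu,\nu$ be probability vectors on $\Pi^2$ and let $\omega=\mu\otimes\nu$. For integers $i,k\ge0$ put
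\[ A_i=\{2^{-i-1}<\mu\le2^{-i}\},\quad B_i=\{2^{-i-1}<\nu\le2^{-i}\},\quad\Gamma_k=\bigcup_{i=0}^kA_i\times B_{k-i}. \]
The sets $\Gamma_k$ partition the support of $\omega$, and $2^{-k-2}<\omega\le2^{-k}$ on $\Gamma_k$. Let $\gamma_k$ and $\bar\gamma_k$ be the $\omega$-measures of the parts of $\Gamma_k$ on which $G=1$ and $G=0$, respectively. Then $\sum_k(\gamma_k+\bar\gamma_k)=1$ and
\begin{equation}\label{eq:levels}
\sum G\,\omega^{1-\theta}\le2^{\theta(q+2)}\sum_k2^{\theta(k-q)}\gamma_k.
\end{equation}

The $\ell_2$-norm of $\mu$ restricted to $A_i$ is at most $(2^{-i}\mu(A_i))^{1/2}$, and similarly for $\nu$. By Lemma \ref{gadget}(ii) and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:disc}
\gamma_k-p\bar\gamma_k\le\sum_{\Gamma_k}W\omega\le2v\,2^{-k/2}\sum_{i=0}^k\big(\mu(A_i)\nu(B_{k-i})\big)^{1/2}\le2\cdot2^{(q-k)/2}.
\end{equation}

We claim that for every integer $t\ge1$,
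\begin{equation}\label{eq:excess}
(2^{\theta t}-1)\gamma_{q+t}\le\bar\gamma_{q+t}+2\theta t\,2^{-t/4}.
\end{equation}
If $t\le2q$, then $2^{\theta t}-1\le\theta t\le1/p$, and \eqref{eq:excess} follows from \eqref{eq:disc}. If $t>2q$, we count the points of $\Gamma_{q+t}$ to get $\gamma_{q+t}\le v^42^{-q-t}\le2^{q-t}\le2^{-t/2}$. Since $2^{\theta t}-1\le\theta t\,2^{t/4}$, \eqref{eq:excess} holds in this case too.

Now $2\sum_{t\ge1}t\,2^{-t/4}<67$, so \eqref{eq:excess} yields
\[ \sum_k2^{\theta(k-q)}\gamma_k\le\sum_k(\gamma_k+\bar\gamma_k)+67\theta=1+67\theta\le2^{97\theta}. \]
By \eqref{eq:levels}, $\beta(G)\le2^{\theta(q+99)}\le(2^{100}v^2)^\theta\le(\Lambda K)^\theta$.
\end{proof}

\begin{proposition}\label{lower}
Let $Z=H^{\otimes\tau}\otimes I_j$, a matrix of order $N=v^{2\tau}j$, and let $D\ge1$. If an operator $Y$ with $\|Y-Z\|\le1/2$ $\,D$-factors through $\li^M$, then
\[ M\ge N\,\Lambda^{-\tau}\,v^{-6p\log_2(2D)}. \]
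\end{proposition}

\begin{proof}
Put $\cG=G^{\otimes\tau}\otimes I_j$. Then $|Z|=K^{-\tau}\cG$, and every row of $|Z|$ has sum $1$. On the support of $\cG$ we have, entrywise,
\[ |Y|^{1-\theta}\ge K^{\tau\theta}\min(|Y|,K^{-\tau})\ge K^{\tau\theta}\big(|Z|-|Y-Z|\big). \]
Summing, we obtain
\begin{equation}\label{eq:below}
\sum_{x,y}\cG(x,y)|Y(x,y)|^{1-\theta}\ge\tfrac12K^{\tau\theta}N.
\end{equation}

Write $Y=AB$ through $\li^M$, with $\|B\|\le1$ and $\|A\|\le D$. The numbers $a_i=\sum_x|A(x,i)|$ satisfy $\sum_ia_i\le DN$, while $\sum_y|B(i,y)|\le1$ for every $i$. We use the subadditivity of $t\mapsto t^{1-\theta}$, then Lemmas \ref{mult} and \ref{corruption}, and finally H\"older's inequality:
\begin{equation}\label{eq:above}
\begin{aligned}
\sum_{x,y}\cG(x,y)|Y(x,y)|^{1-\theta}&\le\sum_{i=1}^M\sum_{x,y}\cG(x,y)\big|A(x,i)B(i,y)\big|^{1-\theta}\\
&\le(\Lambda K)^{\tau\theta}\sum_{i=1}^Ma_i^{1-\theta}\le(\Lambda K)^{\tau\theta}M^\theta(DN)^{1-\theta}.
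\end{aligned}
\end{equation}
Comparing \eqref{eq:below} with \eqref{eq:above} gives $N\le(2D)^{1/\theta}\Lambda^\tau M$. It remains to note that $1/\theta=2pq\le6p\log_2v$.
\end{proof}

\section{The final construction}\label{sec:final}

We now prove Theorem \ref{main}. Given $\lambda>4$, choose a prime $p$ so large that $\kappa=p/(p-1)$ satisfies $(1+\sqrt\kappa)^2<\lambda$. Take $\delta$ from Proposition \ref{projection}, an even integer $L\ge6/\delta$, and $\Lambda$ from Lemma \ref{corruption}. All these numbers depend only on $\lambda$.

Given $D\ge2$, put
\[ m=\lceil6p\log_2(4\lambda D)\rceil+2,\qquad\tau=L+\dots+L^m,\qquad v_0=2(2L)^m\Lambda^\tau. \]
Since $m\le\tau\le2L^m$, both $\tau$ and $\log v_0$ are bounded by a power of $D$ with exponent depending only on $\lambda$. So there is $C=C(\lambda)$ such that, for all $D\ge2$,
\begin{equation}\label{eq:C}
4\tau\le D^C\qquad\text{and}\qquad v_0^{4\tau}\le\exp(D^C).
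\end{equation}

Let $n\ge\exp(D^C)$, and let $v$ be the largest admissible number with $v^{2\tau}\le n$. It exists because $p+1$ is admissible and $p+1\le v_0$. The next admissible number is $pv+1\le v^2$, so $n<v^{4\tau}$. In particular, $v>v_0$. The positive integer $n_1=(2L/v)^mv^{2\tau}$ is thus at most $n$. Putting $j=\lfloor n/n_1\rfloor$ and $n_0=jn_1$, we have $n/2<n_0\le n$.

Let $H$ be the matrix of Section \ref{sec:rect} corresponding to $p$ and $v$. By Lemma \ref{gadget}(i) and Proposition \ref{tensor}, there is a $(\kappa,\delta)$-chain of length $m$ with $\dim E_0=n_0$ and $T_{m+1}=H^{\otimes\tau}\otimes I_j$. The order of $T_{m+1}$ is $(v/2L)^mn_0$. Proposition \ref{projection} gives a projection $P_0$ on an $\li$-space, with $\|P_0\|\le\lambda$ and range $X_0$ of dimension $n_0$. It also gives an operator $Y$ with $\|Y-T_{m+1}\|\le1/2$ that $2\lambda$-factors through $X_0$.

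Suppose that $X_0$ $D$-embeds into $\li^M$. By Lemma \ref{extend}, $Y$ $2\lambda D$-factors through $\li^M$. Proposition \ref{lower} and the choice of $m$ now give
\begin{equation}\label{eq:final}
M\ge(v/2L)^mn_0\,\Lambda^{-\tau}v^{2-m}=\frac{2v^2}{v_0}\,n_0\ge2vn_0>n^{1+1/(4\tau)}.
\end{equation}
By \eqref{eq:C}, $M>n^{1+D^{-C}}$.

Let $P$ be the direct sum of $P_0$ and the identity of $\li^{n-n_0}$. Its range $X$ has dimension $n$ and contains $X_0$, which proves (iii). Assertions (i) and (ii) follow from Proposition \ref{projection}. For the last assertion of the theorem, take $D=(\log n)^{1/C}$ and $M=n$. The proof of Theorem \ref{main} is complete. \qed

\begin{remark}\label{powers}
The power of $\log n$ can be made arbitrarily large by increasing $\lambda$. Run the construction with $\lambda=5$ and $D=(\log n)^{1/C}$, and fix an integer $t\ge1$. The projection $P_0^{\otimes t}$ has norm at most $5^t$, and $Y^{\otimes t}$ $10^t$-factors through its range $X_t$. The left side of \eqref{eq:below} is multiplicative under tensor products, and \eqref{eq:above} applies to $Y^{\otimes t}$ and $\cG^{\otimes t}$. So if $X_t$ $D^t$-embeds into $\li^M$, the computation \eqref{eq:final} gives $M\ge(2vn_0)^t>\dim X_t$. Hence, with $k=\dim X_t$,
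\[ d(X_t,\li^k)\ge(\log n)^{t/C}\ge(t^{-1}\log k)^{t/C}. \]
\end{remark}

\section{Banach lattices and almost linear embeddings}\label{sec:appl}

\subsection{Complemented subspaces of $\ell_1^N$ and lattices}
Our examples also give a finite-dimensional counterpart of the main result of \cite{HMST}.

\begin{corollary}\label{lattice}
For every $\lambda>4$ there is $c>0$ with the following property. For all large $n$, some $\li^N$ and some $\ell_1^N$ contain $\lambda$-complemented subspaces of dimension $n$ whose distance to every space with a $1$-unconditional basis is at least $(\log n)^c$.
\end{corollary}

\begin{proof}
We first recall the argument behind the result of \cite{LP68} quoted in the introduction. Let $F$ have a normalized $1$-unconditional basis $(e_i)_{i\le n}$. Suppose that its identity factors as $BA$ through $\ell_1^N$, with $\|B\|\le1$ and $\|A\|\le\gamma$. For $a=\sum a_ie_i$ put $\sigma_j(a)=(\sum_i|a_iA(j,i)|^2)^{1/2}$. Since $\sum_j|A(j,i)|\ge1$ for each $i$, the triangle inequality in $\ell_2$ and Khintchine's inequality give
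\[ \Big(\sum_i|a_i|^2\Big)^{1/2}\le\sum_j\sigma_j(a)\le\sqrt3\,\gamma\|a\|. \]
In particular, the columns of $B$ have Euclidean norm at most $\sqrt3\gamma$. So
\[ \sum_i|a_i|=\sum_j\sum_iB(i,j)A(j,i)|a_i|\le\sqrt3\,\gamma\sum_j\sigma_j(a)\le3\gamma^2\|a\|, \]
and $d(F,\ell_1^n)\le3\gamma^2$.

Take $P$ and $X$ from Theorem \ref{main} with $d(X,\li^n)\ge(\log n)^{1/C}$. The identity of $X^*$ $\lambda$-factors through $\ell_1^N$. If $d(X^*,F)=t$, we may therefore take $\gamma=\lambda t$, and we obtain $(\log n)^{1/C}\le3\lambda^2t^3$. This proves the assertion for $X^*$, and by duality for $X$. Finally, the range of $P^*$ is $\lambda$-complemented in $\ell_1^N$ and $\lambda$-isomorphic to $X^*$.
\end{proof}

\subsection{Embeddings of almost linear dimension}
The proof of Theorem \ref{upper} combines a change of density in the manner of Johnson and Jones \cite{JJ78} with random sampling of coordinates, as in Schechtman \cite{Sc87}. One sample only approximates the identity in a Euclidean norm, so we iterate on the error.

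\begin{lemma}\label{sample}
Let $X$ be the $n$-dimensional range of a projection $P$ on $\li^N$ with $\|P\|\le\lambda$. Suppose that $s\ge\log(4N)$ and that the integer $k\ge1$ satisfies $(s/8\lambda^2)^k\ge8\lambda^2n^3$. Then $X$ $(8\lambda)^k$-embeds into $\li^M$ for some $M\le8ksn$.
\end{lemma}

\begin{proof}
Let $(x_a)_{a\le n}$ be an Auerbach basis of $X$, with biorthogonal functionals $\xi_a$. The row vector $u$ given by $u_j=\lambda^{-1}\sum_a|\xi_a(Pe_j)|$ satisfies $\sum_ju_j\le n$ and $|P(i,j)|\le\lambda u_j$. Put $w=\sum_{t\ge0}(2\lambda)^{-t}u|P|^t$, where $|P|$ is the entrywise modulus. Then
\[ \sum_jw_j\le2n,\qquad|P(i,j)|\le\lambda w_j,\qquad\sum_iw_i|P(i,j)|\le2\lambda w_j. \]
Write $\|x\|_w^2=\sum_jw_j|x(j)|^2$. It follows that $\|Pe_j\|_w^2\le2\lambda^2w_j^2$. The Cauchy--Schwarz inequality applied to $x=Px$ gives $\|x\|\le\lambda\|x\|_w$ for $x\in X$.

Let $\eta$ be a random diagonal matrix with independent entries, where $\eta_j=1/\pi_j$ with probability $\pi_j=\min(1,sw_j)$ and $\eta_j=0$ otherwise. If $w_j=0$, then $\eta_j=0$ and $Pe_j=0$. The expected number of nonzero entries of $\eta$ is at most $2sn$. The operator $T=P(I-\eta)|_X$ maps $X$ into $X$, and
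\[ \E\|Tx\|_w^2=\sum_{0<\pi_j<1}(\pi_j^{-1}-1)|x(j)|^2\|Pe_j\|_w^2\le\frac{2\lambda^2}s\|x\|_w^2. \]
For fixed $i$, each variable $\zeta_j=(s/\lambda)|P(i,j)|\eta_j$ is either constant or takes values in $[0,1]$. Hence $\E e^{\zeta_j}\le e^{2\E\zeta_j}$. As $\sum_j\E\zeta_j\le s$, the probability that $\sum_j\zeta_j>3s$ is at most $e^{-s}\le1/(4N)$.

Therefore, for given $y_1,\dots,y_n\in X$, each of the following conditions fails with probability at most $1/4$:
\[ |\operatorname{supp}\eta|\le8sn,\qquad\|P\eta\|\le3\lambda,\qquad\sum_a\|Ty_a\|_w^2\le\frac{8\lambda^2}s\sum_a\|y_a\|_w^2. \]
We use this $k$ times. Starting from $Q_0=I$, choose $\eta^{(i)}$ and the corresponding $T_i$ so that all three conditions hold for $y_a=Q_{i-1}x_a$, and put $Q_i=T_iQ_{i-1}$. Then $\|Q_i\|\le(4\lambda)^i$ and
\[ \|Q_k\|\le\sum_a\|Q_kx_a\|\le\lambda\sqrt n\,\big(2n^2(8\lambda^2/s)^k\big)^{1/2}\le\frac12. \]

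For $x\in X$, let $\mathcal Jx$ consist of the restrictions of $Q_{i-1}x$ to the supports of $\eta^{(i)}$, for $1\le i\le k$. This maps $X$ into $\li^M$ with $M\le8ksn$, and $\|\mathcal J\|\le(4\lambda)^{k-1}$. The identity
\[ x-Q_kx=\sum_{i=1}^kP\eta^{(i)}Q_{i-1}x \]
gives $\|x\|\le6\lambda k\|\mathcal Jx\|$. Since $6\lambda k(4\lambda)^{k-1}\le(8\lambda)^k$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Let $X$ be an $n$-dimensional $P_\lambda$-space, with $n$ large in terms of $\lambda$ and $\eps$. Recall that a space $D$-isomorphic to $X$ is a $P_{\lambda D}$-space. A $1/2$-net in the dual sphere shows that $X$ $2$-embeds into $\li^N$ with $N\le25^n$.

Apply Lemma \ref{sample} to this copy of $X$, with $s=5n$ and $k=4$. We find that $X$ $D_1$-embeds into $\li^{N_1}$, where $D_1=2(16\lambda)^4$ and $N_1\le160n^2$. Apply the lemma again to the new copy, with $s=n^{\eps/2}$ and $k=\lceil7/\eps\rceil$. We obtain an embedding of $X$ into $\li^M$ with $M\le8kn^{1+\eps/2}\le n^{1+\eps}$. Its distortion is at most $D_1(8\lambda D_1)^k\le(2\lambda)^{C_0/\eps}$ for a suitable absolute constant $C_0$.
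\end{proof}

\end{document}
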